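\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf{1}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The inviscid limit of the Benjamin-Ono-Burgers equation for large times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe the solutions of the Benjamin-Ono-Burgers equation on the line when the viscosity $\eps$ tends to $0$ and the time $t$ tends to infinity, at any relative rate. For every real datum in $L^2(\R)$, the solution splits into solitons and radiation. Their evolution in the slow time $\eps t$ is given explicitly by the Lax operator of the datum. We also prove that, for small $\eps$, self-similar solutions are not determined by their mass. In particular, there is a nonzero self-similar solution of mass zero.
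\end{abstract}

\section{Introduction}

We consider the initial value problem for the Benjamin-Ono-Burgers (BOB) equation
\begin{equation}\label{BOB}
\left\{\begin{array}{l}
\partial_tu-\mathcal{H}\partial_x^2u+\partial_x(u^2)=\eps\,\partial_x^2u,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
Here $x\in\R$, $t\ge0$, $\eps>0$, the unknown $u$ is real-valued, and
$$
\mathcal{H}f(x)=\text{p.v.}\,\frac1\pi\int_\R\frac{f(y)}{x-y}\,dy ,
$$
so that $\mathcal H\partial_x=|D|$ with $D=-i\partial_x$. (The function $2u(t,-x)$ solves the equation in the form used in \cite{Mo}.) This model was derived in solar physics by Edwin and Roberts \cite{ER}. For $\eps=0$ it is the Benjamin-Ono (BO) equation, whose solitons are $Q_c(x-ct)$ with
$$
Q_c(x)=\frac{2c}{1+c^2x^2},\qquad c>0 .
$$

The question of the convergence of BOB to BO as $\eps\to0$ was raised by Tao \cite{Ta}. It was answered by Guo, Peng, Wang and Wang \cite{GPWW} in $H^s(\R)$, $s\ge1$, by Molinet \cite{Mo} in the energy space $H^{1/2}$, and by Chen, Guo and Han \cite{CGH} for small data in a subspace of $L^2(\R)$. These results concern a fixed time interval, on which the viscosity leaves no trace in the limit. Its effect is felt at times of order $1/\eps$. On that scale, formal perturbation theory predicts that each soliton keeps its shape while its parameter decreases according to $\dot c=-\eps c^3$ (see \cite{Ma}, \cite{GSS}). Rigorous results of this kind are available for related problems, for instance near a single soliton in a slowly varying potential \cite{HZ}, or for periodic KdV with random forcing or typical data (see the survey \cite{HuK}). We know of none for \eqref{BOB} with general data. Even for $\eps=0$, the large time behavior was understood only recently. Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for smooth decaying data, Pan and Tian \cite{PT} weakened their assumptions, and Badreddine, Killip and Vi\c san \cite{BKV} found the asymptotics along rays for all $L^2$ data. These works rest on G\'erard's explicit formula \cite{Ge2}, which has no known analogue for $\eps>0$.

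The first aim of this paper is to prove the prediction of perturbation theory for every $u_0\in L^2(\R)$, together with the corresponding law for the radiation (Theorem \ref{main}). No smallness, decay or spectral assumption is made, and there may be infinitely many solitons. In place of the explicit formula we use an interaction Morawetz estimate, in the spirit of \cite{Bo} and \cite{PV}, whose densities are built from the resolvent of the Lax operator. It holds uniformly in $\eps$, and shows that at most times the solution is a sum of separated solitons and of a wave of small amplitude. At such times we can compute the effect of the viscosity on the spectral measure of the Lax operator. This leads to a closed linear transport equation, which is solved explicitly.

Our second result concerns the limit $t\to\infty$ for a fixed small $\eps$. For the Burgers and KdV-Burgers equations, the large time profile of an integrable solution is the self-similar solution of Burgers' equation with the same mass $\int u_0$ (\cite{Ho}, \cite{ABS}). Equation \eqref{BOB} is invariant under the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$, which preserves the mass, and Dix \cite{Di} obtained self-similar asymptotics for it when the data are small. One could expect the mass to determine the profile for large data as well. Theorem \ref{self} shows that this is false when $\eps$ is small.

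\section{Main result and proof}

We write $\|\cdot\|$ for the norm of $L^2(\R)$, $\la f,g\ra=\int f\bar g$, and $\hat f(\xi)=\int e^{-ix\xi}f(x)\,dx$. Let $\Pi=\one_{[0,\infty)}(D)$, $v_+=\Pi v$, $L^2_+=\Pi L^2$ and $H^s_+=\Pi H^s$. By the standard parabolic theory, for real $u_0\in L^2$ the problem \eqref{BOB} has a unique solution $u^\eps\in C(\R_+;L^2)$. For $t>0$ it is smooth with values in $H^\infty$, and
\begin{equation}\label{energy}
\|u^\eps(t)\|^2+2\eps\int_0^t\|\partial_xu^\eps\|^2\,dt'=\|u_0\|^2 .
\end{equation}

The Lax operator of a real function $v\in L^2$ acts on $L^2_+$ by
$$
L_vf=Df-T_vf,\qquad T_vf=\Pi(vf).
$$
We use the following known facts. The second is due to Wu \cite{Wu} for decaying $v$. For $v\in L^2$, both can be found in \cite[Section 3]{BKV}.
\begin{itemize}
\item[(L1)] $L_v$ is self-adjoint with domain $H^1_+$ and essential spectrum $[0,\infty)$, and its resolvent depends continuously on $v\in L^2$. For each $A$ there is $\kappa>0$ such that, uniformly for $\|v\|\le A$, one has $L_v+\kappa\ge1$ and $\|(L_v+\kappa)^\sigma f\|\simeq\|f\|_{H^\sigma}$ for $|\sigma|\le1$.
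\item[(L2)] The eigenvalues of $L_v$ are negative and simple. If $L_vf=\lambda f$, then $\hat f$ is continuous on $[0,\infty)$,
$$
\lambda\hat f(0)=-\la f,v_+\ra\quad\text{and}\quad|\la f,v_+\ra|^2=2\pi|\lambda|\,\|f\|^2 .
$$
\end{itemize}
The spectral measure $\mu_v$ is defined by $\int\phi\,d\mu_v=\la\phi(L_v)v_+,v_+\ra$. Its total mass is $\|v\|^2/2$. By (L2), it has no atom in $[0,\infty)$, and on $(-\infty,0)$ it consists of an atom of mass $2\pi|\lambda|$ at each eigenvalue $\lambda$.

\begin{theorem}\label{main}
Let $u_0\in L^2(\R)$ be real and let $\mu=\mu_{u_0}$. Let $\lambda_1<\lambda_2<\cdots<0$ be the eigenvalues of $L_{u_0}$, let $N\in\{0,1,\dots,\infty\}$ be their number, and set
$$
c_j(\tau)=\frac{2|\lambda_j|}{\sqrt{1+8\lambda_j^2\tau}},\qquad\tau\ge0 .
$$
{\rm (i)} As $\eps\to0$,
\begin{equation}\label{law}
\sup_{t\ge0}\ \Bigl|\,\|u^\eps(t)\|^2-2\pi\sum_jc_j(\eps t)-2\int_0^\infty e^{-2\eps t\lambda^2}d\mu(\lambda)\Bigr|\longrightarrow0 .
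\end{equation}
{\rm (ii)} Let $\eps_n\to0$ and $t_n\to\infty$, with $\eps_nt_n\to\tau\in[0,\infty)$. There are integers $N_n\le N$ tending to $N$ and real numbers $x_{n,j}$ such that
\begin{equation}\label{res}
u^{\eps_n}(t_n)=\sum_{j=1}^{N_n}Q_{c_j(\tau)}(\cdot-x_{n,j})+r_n,\qquad
\lim_{n\to\infty}\frac{x_{n,j}}{t_n}=\int_0^1c_j(\tau s)\,ds ,
\end{equation}
where $\sup_y\|r_n\|_{L^2(y,y+1)}\to0$ and, for all bounded continuous functions $a$ and $\psi$,
\begin{equation}\label{rad}
\int_\R a\Bigl(\frac x{t_n}\Bigr)|\psi(D)\Pi r_n|^2dx\longrightarrow
\int_0^\infty a(-2\lambda)|\psi(\lambda)|^2e^{-2\tau\lambda^2}d\mu(\lambda).
\end{equation}
\end{theorem}

Note that $c_j'=-c_j^3$. Thus no soliton is created or destroyed, and each one follows the predicted law. The energy of the radiation at frequency $\lambda$ travels with velocity $-2\lambda$ and is damped at the linear rate. If $\eps_nt_n\to\infty$, then $u^{\eps_n}(t_n)\to0$ in $L^2$ by \eqref{law}, so all the regimes $\eps\to0$, $t\to\infty$ are covered. The theorem does not determine the phase of the radiation, and it locates the solitons only up to $o(t_n)$.

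\proof The argument has five steps. We fix $A=\|u_0\|$ and the number $\kappa$ given by (L1). All the potentials below satisfy $\|v\|\le A$. Implicit constants may depend on $A$ and on the test functions, but not on $\eps$ or $t$.

\medskip\noindent
{\bf Step 1.} {\it The Lax pair in the presence of viscosity.}\\
For real $v\in H^\infty$, let $P_v$ be the antisymmetric operator
$$
P_v=iD^2-2iDT_v+2v_+' .
$$
If $F=\partial_x|D|v-\partial_x(v^2)$, then $F_+=P_vv_+$ and $-T_F=[P_v,L_v]$ (see \cite{Wu}, \cite{KLV}, \cite[Section 3]{BKV}). Hence $u=u^\eps$ satisfies, for $t>0$,
\begin{equation}\label{lax}
\partial_tu_+=P_uu_++\eps u_+'',\qquad\partial_tL_u=[P_u,L_u]-\eps T_{u''} .
\end{equation}
As in \cite{KLV}, we work with $m=(L_u-z)^{-1}u_+\in H^\infty_+$, where $z\in\C\setminus\R$ or $z=-\kappa$. Differentiating $(L_u-z)m=u_+$ gives
\begin{equation}\label{mt}
\partial_tm=P_um+\eps(L_u-z)^{-1}\Pi\bigl(u''(1+m)\bigr).
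\end{equation}

To localize in space we use the shifts $S_kf=e^{ikx}f$, $k\ge0$, which also underlie the explicit formula of \cite{Ge2}. They act on $L^2_+$, with adjoints $S_k^*f=\Pi(e^{-ikx}f)$. The commutator $E_k=[T_v,S_k]$ is given by
$$
E_kf=\one_{[0,k]}(D)(e^{ikx}vf).
$$
Since $\|vf\|_{L^1}\le A\|f\|$, we have $\|E_k\|\lesssim k^{1/2}$ and $\|DE_k\|\lesssim k^{3/2}$ in operator norm on $L^2_+$. From $DS_k=S_k(D+k)$ we get
\begin{align}
[S_k,L_v]&=-kS_k+E_k=O(k^{1/2}+k),\label{c1}\\
[S_k,P_v]+2ikS_kL_v&=-ik^2S_k+2iDE_k=O(k^{3/2}+k^2).\label{c2}
\end{align}

For the soliton we have $\widehat{Q_c}=2\pi e^{-|\xi|/c}$, and $q=\Pi Q_c=ic/(cx+i)$ satisfies
\begin{equation}\label{sol}
|q|^2=\frac c2Q_c,\qquad L_{Q_c}q=-\frac c2q,\qquad\|q\|^2=\pi c,\qquad\|Q_c'\|^2=\pi c^3 .
\end{equation}
We need the following converse. It is the simplest case of the spectral characterization of multisolitons (\cite{Su}; see also \cite{PT}), and we include a proof.

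\begin{lemma}\label{rigid}
If $v\in L^2$ is real and nonzero and $L_vv_+=\lambda v_+$, then $v$ is a translate of $Q_{-2\lambda}$.
\end{lemma}
\begin{proof}
Let $f=v_+$. By (L2), $\lambda<0$, $\|f\|^2=2\pi|\lambda|$ and $\hat f(0)=2\pi$. Set $g_k=(S_k^*f-f)/k$. The adjoint of the identity in \eqref{c1} gives
$$
(L_v-\lambda)g_k=-S_k^*f+\Pi\Bigl(v\,e^{-ikx}\,\frac1k\one_{[0,k]}(D)f\Bigr).
$$
As $k\to0$, the function $k^{-1}\one_{[0,k]}(D)f$ is uniformly bounded and tends pointwise to $\hat f(0)/2\pi=1$. So the right-hand side tends to $-f+v_+=0$ in $L^2$. Since $\lambda$ is a simple isolated eigenvalue, $g_k-\alpha_kf\to0$ in $L^2$ for some $\alpha_k\in\C$. On the other hand, $\hat g_k\to(\hat f)'$ in $\mathcal D'(0,\infty)$. Hence $\alpha_k$ has a limit $\alpha$, and $\hat f(\xi)=2\pi e^{\alpha\xi}$ for $\xi>0$, with $\re\alpha<0$. Thus $v$ is a translate of some $Q_c$, and $c=-2\lambda$ by \eqref{sol}.
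\end{proof}

\noindent
{\bf Step 2.} {\it An interaction Morawetz estimate.}\\
To a potential $v$ we associate $g=v_+$, $f=(L_v+\kappa)^{-1}v_+$ and the densities
$$
\rho_0=|f|^2,\qquad\rho_1=\re(f\bar g),\qquad\rho_2=|g|^2 .
$$
Since $\rho_1^2\le\rho_0\rho_2$, the function
$$
\Gamma(x,y)=\rho_0(x)\rho_2(y)+\rho_2(x)\rho_0(y)-2\rho_1(x)\rho_1(y)
$$
is nonnegative. We set
$$
\mathcal M(v)=\iint\frac{\Gamma(x,y)}{1+(x-y)^2}\,dx\,dy .
$$

\begin{proposition}\label{mor}
For all $\eps>0$ and $T\ge1$,
$$
\frac1T\int_0^T\mathcal M(u^\eps(t))\,dt\lesssim(1+\sqrt{\eps T})\,T^{-1/3}.
$$
\end{proposition}
\begin{proof}
Take $v=u=u^\eps(t)$ and drop the subscript $u$. We have $\|f\|_{H^1}+\|g\|\lesssim1$ and $Lf=g-\kappa f$. By \eqref{lax} and \eqref{mt},
$$
\partial_tf=Pf+\eps f_1,\qquad\partial_tg=Pg+\eps g'',
$$
where $\|f_1\|\lesssim\|u''(1+f)\|_{H^{-1}}\lesssim\|u'\|$, by (L1) and because $H^1$ is an algebra.

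For $k\ge0$, the contributions of $P$ to the time derivatives of $\int e^{ikx}\rho_0$ and $\int e^{ikx}\rho_1$ are respectively
$$
\la[S_k,P]f,f\ra\qquad\text{and}\qquad\tfrac12\la[S_k,P]f,g\ra+\tfrac12\la[S_k,P]g,f\ra .
$$
By \eqref{c1} and \eqref{c2}, up to $O(k^{3/2}+k^2)$ they are equal to
$$
-ik\bigl(\la S_kLf,f\ra+\la S_kf,Lf\ra\bigr)\qquad\text{and}\qquad
-ik\bigl(\la S_kLf,g\ra+\la S_kg,Lf\ra\bigr).
$$
Therefore, for $j=0,1$,
\begin{equation}\label{dens}
\partial_t\rho_j=2\partial_x(\rho_{j+1}-\kappa\rho_j)+e_j+\eps d_j ,
\end{equation}
where $e_j\in L^1$ is real, $|\hat e_j(k)|\lesssim|k|^{3/2}+k^2$, $d_0=2\re(f_1\bar f)$ and $d_1=\re(f_1\bar g+f\bar g'')$.

For $R\ge1$ let
$$
a_R(x)=R\arctan\frac xR=R\int_0^\infty e^{-Rk}\,\frac{\sin kx}k\,dk .
$$
The corresponding integrals over $[\delta,\infty)$ are $O(R)$ uniformly in $\delta$ and $x$, so this formula may be integrated against $e_j$. Uniformly in $y$, we obtain
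$$
\Bigl|\int a_R(x-y)e_j(x)\,dx\Bigr|\lesssim R^{-1/2},\qquad
\Bigl|\int a_R(x-y)d_j(x)\,dx\Bigr|\lesssim R\|u'\| ,
$$
where the term $f\bar g''$ has been integrated by parts once. The quantity
$$
\mathcal I(t)=\iint a_R(x-y)\rho_0(x)\rho_1(y)\,dx\,dy
$$
is $O(R)$. We differentiate it using \eqref{dens}. The terms containing $\kappa$ cancel, and since $a_R'$ is even,
$$
\mathcal I'(t)=\iint a_R'(x-y)\Gamma(x,y)\,dx\,dy+O\bigl(R^{-1/2}+\eps R\|u'\|\bigr).
$$
Now $a_R'(x)\ge(1+x^2)^{-1}$, and $\eps\int_0^T\|u'\|\,dt\lesssim\sqrt{\eps T}$ by \eqref{energy}. Hence
$$
\int_0^T\mathcal M(u)\,dt\lesssim R+TR^{-1/2}+R\sqrt{\eps T},
$$
and we choose $R=T^{2/3}$.
\end{proof}

\begin{lemma}\label{prof}
Let $\{v_n\}$ be bounded in $H^1$, with $\mathcal M(v_n)\to0$. If $v_n(\cdot+y_n)\rightharpoonup v\ne0$, then $v$ is a translate of some $Q_c$.
\end{lemma}
\begin{proof}
By translation invariance we may take $y_n=0$. The functions $f_n$, $g_n$ associated to $v_n$ are bounded in $H^1$. Passing to the limit in $(L_{v_n}+\kappa)f_n=g_n$, we see that they converge weakly in $H^1$, hence pointwise, to the functions $f$, $g$ associated to $v$. By Fatou's lemma $\mathcal M(v)=0$, so $\Gamma\equiv0$. Integrating $\Gamma$ over $\R^2$ gives $\|f\|^2\|g\|^2=(\re\la f,g\ra)^2$. Thus $f$ is a multiple of $g$, which means that $v_+$ is an eigenfunction of $L_v$. Lemma \ref{rigid} applies.
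\end{proof}

\noindent
{\bf Step 3.} {\it Computation of the viscous term.}\\
For $z\in\C\setminus\R$ let $\phi_z(\lambda)=(\lambda-z)^{-1}$. Let $\mathcal R$ be the space of those finite linear combinations of the $\phi_z$ that are $O(|\lambda|^{-3})$ at infinity. For every $\phi\in C^1_c(\R)$ there is a sequence $\phi^{(l)}\in\mathcal R$ with
\begin{equation}\label{dense}
\|(1+\lambda^2)(\phi^{(l)}-\phi)\|_{W^{1,\infty}}\to0 .
\end{equation}
Indeed, approximate $(1+\lambda^2)\phi$ by Riemann sums of its Poisson integral at a small height, and divide by $1+\lambda^2$. In particular, $\mathcal R$ is dense in the space $C_0(\R)$ of continuous functions vanishing at infinity.

For $v\in H^1$ and $0\le k\le1$, set $m=(L_v-z)^{-1}v_+$, $\tilde m=(L_v-\bar z)^{-1}S_k^*v_+$ and
$$
\mathcal G_{\phi_z}(v,k)=-\int v'\,\partial_x\bigl[(1+m)\overline{\tilde m}+S_km\bigr]dx .
$$
We define $\mathcal G_\phi$ for $\phi\in\mathcal R$ by linearity. By (L1),
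\begin{equation}\label{Gb}
|\mathcal G_\phi(v,k)|\lesssim\|v'\| .
\end{equation}
By \eqref{lax}, \eqref{mt} and \eqref{c2}, the solution $u=u^\eps$ satisfies, for $\phi\in\mathcal R$,
\begin{equation}\label{evol}
\frac d{dt}\la S_k\phi(L_u)u_+,u_+\ra=-2ik\la S_kL_u\phi(L_u)u_+,u_+\ra+\eps\,\mathcal G_\phi(u,k)+O(k^{3/2}).
\end{equation}
The next proposition turns \eqref{evol} into a closed equation. Define
$$
\mathcal A\phi(\lambda)=\begin{cases}-4\lambda^2\bigl(\phi(\lambda)+\lambda\phi'(\lambda)\bigr)&\text{if }\lambda<0,\\
-2\lambda^2\phi(\lambda)&\text{if }\lambda\ge0.\end{cases}
$$
Note that $\mathcal A\phi\in C_0(\R)$ when $\phi\in\mathcal R$.

\begin{proposition}\label{aver}
Let $\{v_n\}$ be bounded in $H^1$ with $\mathcal M(v_n)\to0$, and let $0\le k_n\to0$. Then, for every $\phi\in\mathcal R$,
$$
\mathcal G_\phi(v_n,k_n)-\la S_{k_n}(\mathcal A\phi)(L_{v_n})\Pi v_n,\Pi v_n\ra\longrightarrow0 .
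$$
\end{proposition}
\begin{proof}
It suffices to prove this along a subsequence. We apply the profile decomposition of bounded sequences of $H^1(\R)$ (\cite{Ge1}, \cite{HK}). By Lemma \ref{prof}, its nonzero profiles are solitons. So there is an at most countable family of numbers $\gamma_j>0$ and of sequences $y^j_n$, with $|y_n^j-y_n^l|\to\infty$ for $j\ne l$ and $\sum_j\|Q_{\gamma_j}\|_{H^1}^2<\infty$, such that for each $J$
$$
v_n=\sum_{j\le J}Q^j+r,\qquad Q^j=Q_{\gamma_j}(\cdot-y_n^j).
$$
The remainder $r=r_n^J$ satisfies $r(\cdot+y^j_n)\rightharpoonup0$ in $H^1$ for $j\le J$, $\limsup_n\|r\|_{H^1}\lesssim1$, and $\|r\|_{L^4}=o(1)$. In this proof, $o(1)$ denotes a quantity that tends to $0$ when we take first $\limsup_{n\to\infty}$ of its modulus and then $J\to\infty$.

We drop the index $n$ and write $L=L_v$, $S=S_k$, $q^j=\Pi Q^j$, $\ell_j=-\gamma_j/2$ and $\theta_j=e^{iky^j}$. As $n\to\infty$, the function $(v-Q^j)(\cdot+y^j)$ is bounded and tends to $0$ locally uniformly. By \eqref{sol}, and since $k\to0$,
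\begin{equation}\label{q}
\|(L-\ell_j)q^j\|+\|Sq^j-\theta_jq^j\|_{H^1}+\|S^*q^j-\bar\theta_jq^j\|\longrightarrow0 .
\end{equation}
The functions $r_+$ and $S^*r_+$ are bounded in $H^1$ and are $o(1)$ in $L^4$, hence in $L^\infty$. The operator $(D-z)^{-1}$ is the convolution with a bounded, exponentially decaying function. Therefore
$$
m_r=(D-z)^{-1}r_+\qquad\text{and}\qquad\tilde m_r=(D-\bar z)^{-1}S^*r_+
$$
are $o(1)$ in $W^{1,\infty}$, and so $\|T_vm_r\|+\|T_v\tilde m_r\|=o(1)$. It follows that, in $H^1$,
\begin{equation}\label{mm}
m=\sum_{j\le J}\phi_z(\ell_j)q^j+m_r+o(1),\qquad
\tilde m=\sum_{j\le J}\overline{\theta_j\phi_z(\ell_j)}\,q^j+\tilde m_r+o(1).
\end{equation}
To see this, apply $L-z$ to the first formula and $L-\bar z$ to the second, and use \eqref{q} and (L1).

In the product $m\overline{\tilde m}$, the terms containing $m_r$, $\tilde m_r$ or two different solitons are $o(1)$ in $H^1$. Since $|q^j|^2=-\ell_jQ^j$ and $\phi_z^2=-\phi_z'$, we obtain, in $H^1$,
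$$
(1+m)\overline{\tilde m}+Sm=\sum_{j\le J}\theta_j\bigl(\phi_z(\ell_j)+\ell_j\phi_z'(\ell_j)\bigr)Q^j+\overline{\tilde m_r}+Sm_r+o(1).
$$
We insert this in the definition of $\mathcal G_{\phi_z}$. The cross terms tend to $0$ as $n\to\infty$, because the translates by $y^j$ of $r$, $\tilde m_r$, $Sm_r$ and $Q^l$, $l\ne j$, tend weakly to $0$ in $H^1$. Moreover, each of the integrals $\int r'\partial_x\overline{\tilde m_r}$ and $\int r'\partial_x(Sm_r)$ equals $\la SD^2\phi_z(D)r_+,r_+\ra+O(k)$. We now take linear combinations in $z$ and use $\|Q_{\gamma_j}'\|^2=4\pi\gamma_j\ell_j^2$. This gives
\begin{equation}\label{G1}
\mathcal G_\phi(v,k)=\sum_{j\le J}\pi\gamma_j\theta_j\,\mathcal A\phi(\ell_j)+\la S(\mathcal A\phi)(D)r_+,r_+\ra+o(1).
\end{equation}

On the other hand, the first formula in \eqref{mm} and the density of $\mathcal R$ show that, for every $\psi\in C_0(\R)$,
$$
\psi(L)v_+=\sum_{j\le J}\psi(\ell_j)q^j+\psi(D)r_++o(1)\quad\text{in }L^2 .
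$$
The approximation is uniform in $J$ because the $q^j$ are asymptotically orthogonal. Hence
$$
\la S\psi(L)v_+,v_+\ra=\sum_{j\le J}\pi\gamma_j\theta_j\,\psi(\ell_j)+\la S\psi(D)r_+,r_+\ra+o(1).
$$
It remains to take $\psi=\mathcal A\phi$ and to compare with \eqref{G1}.
\end{proof}

\noindent
{\bf Step 4.} {\it The limit transport equation.}\\
Let $\eps_n$, $t_n$, $\tau$ be as in (ii). We set $u_n=u^{\eps_n}$, $v_n=u_n(t_n)$, $L_n=L_{v_n}$ and $g_n=\Pi v_n$. The characteristics and the damping factor of $\mathcal A$ are
$$
\begin{array}{lll}
\Lambda_\tau(\lambda)=\lambda(1+8\tau\lambda^2)^{-1/2},&\quad w_\tau(\lambda)=(1+8\tau\lambda^2)^{-1/2}&\quad\text{if }\lambda<0,\\[2pt]
\Lambda_\tau(\lambda)=\lambda,&\quad w_\tau(\lambda)=e^{-2\tau\lambda^2}&\quad\text{if }\lambda\ge0 .
\end{array}
$$
Let $\mu^\tau$ be the image of the measure $w_\tau\mu$ under $\Lambda_\tau$, and let
$$
X_s(\lambda)=-2\int_0^s\Lambda_{\tau s'}(\lambda)\,ds' .
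$$
Each $\Lambda_{\tau s'}$ is strictly increasing, so $X_1$ is one-to-one.

\begin{proposition}\label{kin}
Let $a$ be bounded and continuous. Let $\psi$ be bounded, and continuous outside a finite set containing no atom of $\mu^\tau$. Then
\begin{equation}\label{wig}
\int_\R a\Bigl(\frac x{t_n}\Bigr)|\psi(L_n)g_n|^2dx\longrightarrow\int a(X_1)\,|\psi(\Lambda_\tau)|^2\,w_\tau\,d\mu .
\end{equation}
\end{proposition}
\begin{proof}
Fix $h\ge0$ and let $k_n=h/t_n$. For $s\in[0,1]$, define a complex measure $\nu_{n,s}$ by
$$
\int\phi\,d\nu_{n,s}=\la S_{k_n}\phi(L_v)v_+,v_+\ra,\qquad v=u_n(st_n).
$$
These measures are supported in $[1-\kappa,\infty)$ and have total variation at most $A^2$. Moreover $\nu_{n,0}\rightharpoonup\mu$. For $\phi\in\mathcal R$, \eqref{evol} reads
\begin{equation}\label{evol2}
\frac d{ds}\int\phi\,d\nu_{n,s}=-2ih\int\lambda\phi\,d\nu_{n,s}+\eps_nt_n\,\mathcal G_\phi(u_n(st_n),k_n)+O(t_n^{-1/2}),
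\end{equation}
and \eqref{energy} gives
\begin{equation}\label{H1}
\eps_nt_n\int_0^1\|\partial_xu_n(st_n)\|^2ds\le A^2 .
\end{equation}
By \eqref{Gb}, the viscous term in \eqref{evol2} is $O(\sqrt{\eps_nt_n})$ in $L^2(0,1)$. By Ascoli's theorem and the density of $\mathcal R$, along a subsequence $\nu_{n,s}\rightharpoonup\nu_s$ weak star for every $s$, and $s\mapsto\nu_s$ is weak star continuous. We claim that
\begin{equation}\label{lim}
\int\phi\,d\nu_s=\int\phi\,d\mu+\int_0^s\!\!\int(\tau\mathcal A\phi-2ih\lambda\phi)\,d\nu_{s'}\,ds' .
\end{equation}
This is clear if $\tau=0$. If $\tau>0$, consider
$$
\Delta_n(s)=\mathcal G_\phi(u_n(st_n),k_n)-\int\mathcal A\phi\,d\nu_{n,s},
$$
which is bounded in $L^2(0,1)$. By \eqref{H1}, $\|u_n(st_n)\|_{H^1}\le B$ outside a set of values of $s$ of measure $O(B^{-2})$. By Proposition \ref{mor}, $\mathcal M(u_n(st_n))\to0$ in measure. Proposition \ref{aver} then shows that $\Delta_n\to0$ in measure, hence in $L^1(0,1)$. This proves \eqref{lim} for $\phi\in\mathcal R$, and then for $\phi\in C^1_c(\R)$ by \eqref{dense}.

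Given $\phi\in C^1_c(\R)$, the function $\phi^s=e^{ihX_s}w_{\tau s}\,\phi(\Lambda_{\tau s})$ is $C^1$ in $(s,\lambda)$, vanishes for large $\lambda>0$, and solves
$$
\partial_s\phi^s=\tau\mathcal A\phi^s-2ih\lambda\phi^s,\qquad\phi^0=\phi .
$$
Its values for $\lambda<-\kappa$ play no role. By \eqref{lim}, $s'\mapsto\int\phi^{s-s'}d\nu_{s'}$ is constant on $[0,s]$, which determines $\nu_s$. So the whole sequence converges:
\begin{equation}\label{vague}
\int\phi\,d\nu_{n,s}\longrightarrow\int e^{ihX_s}\phi(\Lambda_{\tau s})\,w_{\tau s}\,d\mu,\qquad\phi\in C_0(\R),\quad0\le s\le1 .
\end{equation}

Next we check that no mass escapes to $\lambda=+\infty$, that is,
\begin{equation}\label{tight}
\limsup_{n\to\infty}\|g_n\|^2\le\mu^\tau(\R).
\end{equation}
For $\tau=0$ this follows from \eqref{energy}. For $\tau>0$, take $h=0$. By (L1) and \eqref{H1}, $\int_0^1\!\int\lambda^2d\nu_{n,s}\,ds$ is bounded. Since $\|u_n(t)\|$ is nonincreasing, \eqref{vague} gives, for $0<\delta<1$,
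$$
\|g_n\|^2\le\frac1\delta\int_{1-\delta}^1\nu_{n,s}(\R)\,ds\longrightarrow\frac1\delta\int_{1-\delta}^1\mu^{\tau s}(\R)\,ds .
$$
Letting $\delta\to0$ yields \eqref{tight}. Consequently $\mu_{v_n}\to\mu^\tau$ narrowly, that is, against all bounded continuous functions.

By \eqref{c1}, $\|[S_{k_n},\psi(L_n)]\|\to0$ for $\psi=\phi_z$, and so for all $\psi\in C_0(\R)$. For such $\psi$, \eqref{vague} with $s=1$ and $\phi=|\psi|^2$ gives \eqref{wig} for $a(x)=e^{ihx}$. The case $h<0$ follows by conjugation, and the case of a general $a$ by L\'evy's continuity theorem. Finally, if $\psi$ is as in the statement and $\tilde\psi\in C_0(\R)$, narrow convergence gives
$$
\|(\psi-\tilde\psi)(L_n)g_n\|^2\longrightarrow\int|\psi-\tilde\psi|^2d\mu^\tau .
$$
The right-hand side can be made arbitrarily small, so \eqref{wig} holds for $\psi$.
\end{proof}

Assertion (i) follows at once. For $\tau>0$, take $t_n=\tau/\eps_n$ and $a=\psi=1$. We find that, as $\eps\to0$,
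$$
\|u^\eps(\tau/\eps)\|^2\longrightarrow2\int w_\tau\,d\mu=2\pi\sum_jc_j(\tau)+2\int_0^\infty e^{-2\tau\lambda^2}d\mu .
$$
For $\tau=0$ the two sides are equal. Both are nonnegative and nonincreasing in $\tau$, and the limit is continuous and vanishes at infinity. The convergence is therefore uniform on $[0,\infty)$.

\medskip\noindent
{\bf Step 5.} {\it Solitons and radiation.}\\
The atoms of $\mu^\tau$ are the points $\Lambda^j=\Lambda_\tau(\lambda_j)=-c_j(\tau)/2$, with masses $2\pi|\Lambda^j|$. Choose disjoint closed intervals $I_j\subset(\frac43\Lambda^j,\frac23\Lambda^j)$ centered at $\Lambda^j$, and fix $j$. We have $\mu_{v_n}(I_j)\to2\pi|\Lambda^j|$, and by (L2) each eigenvalue of $L_n$ in $I_j$ carries at least two thirds of this limit. So for large $n$ there is exactly one such eigenvalue $\lambda_{n,j}$, and $\lambda_{n,j}\to\Lambda^j$.

The eigenfunction $q_{n,j}=\one_{I_j}(L_n)g_n$ is bounded in $H^1$, and $\|q_{n,j}\|^2\to\pi c_j(\tau)$. Since $D\ge0$ on $L^2_+$,
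$$
|\lambda_{n,j}|\,\|q_{n,j}\|^2\le\int v_n|q_{n,j}|^2\le A\,\|q_{n,j}\|\,\|q_{n,j}\|_{L^\infty}.
$$
Thus $\|q_{n,j}\|_{L^\infty}$ is bounded from below. Let $x_{n,j}$ be a point where $|q_{n,j}|$ is maximal. By the $H^1$ bound, the integral of $|q_{n,j}|^2$ over $(x_{n,j}-1,x_{n,j}+1)$ is bounded from below. Hence \eqref{wig} with $\psi=\one_{I_j}$ forces
$$
\frac{x_{n,j}}{t_n}\longrightarrow X_1(\lambda_j)=\int_0^1c_j(\tau s)\,ds .
$$
Now apply \eqref{wig} with $\psi=1-\one_{I_j}$. Since $X_1$ is one-to-one, the limit measure has no atom at $X_1(\lambda_j)$. Therefore
\begin{equation}\label{loc}
(g_n-q_{n,j})(\cdot+x_{n,j})\to0\quad\text{in }L^2_{\rm loc}.
\end{equation}
Suppose that, along a subsequence, $v_n(\cdot+x_{n,j})\rightharpoonup v$ in $L^2$ and $q_{n,j}(\cdot+x_{n,j})\rightharpoonup q$ in $H^1$. The second convergence is locally uniform, so $q\ne0$, $|q|$ is maximal at $0$, and $L_vq=\Lambda^jq$. By \eqref{loc}, $q=v_+$. Lemma \ref{rigid} now gives $v=Q_{c_j(\tau)}$. The limit is thus unique, and $\|q\|^2=\pi c_j(\tau)=\lim\|q_{n,j}\|^2$. We conclude that
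$$
\delta_{n,j}:=\|q_{n,j}-\Pi Q_{c_j(\tau)}(\cdot-x_{n,j})\|\longrightarrow0 .
$$

Choose $N_n\to N$ so slowly that $\sum_{j\le N_n}\delta_{n,j}\to0$, and define $r_n$ by \eqref{res}. Since $\mu^\tau(\{0\})=0$, we have $\mu_{v_n}((-\infty,0))-\sum_{j\le N_n}\mu_{v_n}(I_j)\to0$. Hence
\begin{equation}\label{rp}
\|\Pi r_n-p_n\|\to0,\qquad\text{where }p_n=\one_{[0,\infty)}(L_n)g_n .
\end{equation}
By \eqref{wig}, the image of $|p_n|^2dx$ under $x\mapsto x/t_n$ converges narrowly to a measure without atoms. So $\sup_y\|p_n\|_{L^2(y,y+1)}\to0$, and the same holds for $r_n=2\re\Pi r_n$.

It follows that $\|(D-z)^{-1}p_n\|_{L^\infty}\to0$ for $z\notin\R$, and thus
$$
(L_n-z)^{-1}p_n-(D-z)^{-1}p_n=(L_n-z)^{-1}T_{v_n}(D-z)^{-1}p_n\to0\quad\text{in }L^2 .
$$
By density,
\begin{equation}\label{free}
\|\psi(L_n)p_n-\psi(D)p_n\|\to0
\end{equation}
for all $\psi\in C_0(\R)$. If $\chi$ is a cutoff function equal to $1$ on a large interval, then $\limsup_n\|(1-\chi)(L_n)p_n\|$ is small by narrow convergence, and so is $\limsup_n\|(1-\chi)(D)p_n\|$ by \eqref{free}. Hence \eqref{free} extends to all bounded continuous $\psi$. Now \eqref{rad} follows from \eqref{rp}, \eqref{free} and \eqref{wig} applied to $\psi\one_{[0,\infty)}$. Theorem \ref{main} is proved. \qed

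\section{Non-uniqueness of self-similar solutions}

Let $\Sigma$ be the Hilbert space of real functions $U\in H^1(\R)$ such that $xU\in L^2(\R)$. It embeds continuously in $L^1$ and compactly in $L^4$. If $U\in\Sigma$ satisfies
\begin{equation}\label{P}
|D|U+\eps U'+\frac x2U=U^2 ,
\end{equation}
then $u(t,x)=t^{-1/2}U(x/\sqrt t)$ solves the BOB equation for $t>0$, and $U\in H^\infty$ by parabolic regularity. This solution is bounded in $L^1$, and it tends to $M\delta_0$ as $t\to0$, where $M=\int U$.

\begin{theorem}\label{self}
There exist $\eps_*,c_*>0$ such that, for $0<\eps\le\eps_*$ and $-c_*\log(1/\eps)\le M\le0$, equation \eqref{P} has two solutions $U^-,U^+\in\Sigma$ with
$$
\int_\R U^-=\int_\R U^+=M,\qquad U^-(0)\le0<U^+(0).
$$
\end{theorem}

Hence, for each $M\le0$ and all small $\eps$, two different solutions emanate from $M\delta_0$, and two data of mass $M$ can have different large time profiles. For $M=0$, the datum $U^+\in H^\infty\cap L^1$ has mass zero, and yet the $L^2$ norm of the solution is exactly $(1+t)^{-1/4}\|U^+\|$. For Burgers' equation it would be $o(t^{-1/4})$.

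\proof We use the Leray-Schauder degree, as Jia and \v Sver\'ak \cite{JS} did to construct self-similar solutions of the Navier-Stokes equations. The main point here is that a small solution of \eqref{P} has an oscillating tail on $(-\eps^{-1/2},0)$. This tail contributes a negative term of size $U(0)^2\log(1/\eps)$ to the mass, whatever the sign of $U(0)$.

Set
$$
b=b(U)=\sup_y\|U\|_{L^2(y,y+1)} .
$$
In the first three steps, $U\in\Sigma$ solves \eqref{P}, $b\le1$ and $0<\eps\le1/4$. Constants are independent of $\eps$ and $U$, unless the dependence on $\eps$ is shown by a subscript.

\medskip\noindent
{\bf Step 1.} {\it Uniform local bounds.}\\
Let $\chi\in C_c^\infty(\R)$ be equal to $1$ on $[0,1]$, and let $V=\chi(\cdot-y)U$. The commutator $[|D|,\chi]$ is bounded on $L^2$, and the kernel of $|D|$ off the diagonal is $-\pi^{-1}(x-x')^{-2}$. Splitting $U$ into its parts near $y$ and far from $y$, we get $\|[|D|,\chi(\cdot-y)]U\|\lesssim b$. Since $\|UV\|\lesssim b\|V\|_{L^\infty}\lesssim b^{3/2}\|V'\|^{1/2}$, equation \eqref{P} gives
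$$
\Bigl\|\Bigl(|D|+\eps\partial_x+\frac y2\Bigr)V\Bigr\|\lesssim b+b^{3/2}\|V'\|^{1/2}.
$$
The symbol on the left has real part $|\xi|+y/2$. Hence $\|V'\|\lesssim b(1+|y|)$ for all $y$, and $\|V'\|+y\|V\|\lesssim b$ for $y\ge0$. Therefore
\begin{gather}
\|U'\|_{L^2(y,y+1)}\lesssim b(1+|y|),\qquad|U(y)|\lesssim b(1+|y|)^{1/2}\qquad(y\in\R),\label{l1}\\
\|U\|_{L^2(y,y+1)}\lesssim b/y\qquad(y\ge1).\label{l2}
\end{gather}

Multiplying \eqref{P} by $U'$ gives $4\eps\|U'\|^2=\|U\|^2$. Since $\|U^2\|\lesssim b\|U\|_{H^1}$, the equation then yields $\|xU\|\lesssim\eps^{-1/2}\|U\|$. For $R\ge1$ we have $\|U\|^2\lesssim Rb^2+R^{-2}\|xU\|^2$. Taking $R$ to be a large multiple of $\eps^{-1/2}$, we obtain
\begin{equation}\label{l3}
\|U\|_\Sigma\le C_\eps b .
\end{equation}

\noindent
{\bf Step 2.} {\it The amplitude of the tail is almost constant.}\\
Fix $\eta\in C_c^\infty(-1,1)$, nonnegative, positive on $[-\frac12,\frac12]$, with $\int\eta=1$. For $y\le-2$ set
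$$
e(y)=\int\eta(x-y)U(x)^2dx,\qquad\psi_y(x)=\frac1x\int_{x-y}^\infty\eta .
$$
The function $\psi_y$ is nonpositive and supported in $(-\infty,y+1]$, and $(x\psi_y)'=-\eta(x-y)$. Multiplying \eqref{P} by $4\psi_yU'$ and integrating, we find
\begin{equation}\label{flux}
e(y)=F(y)-4\int\psi_yU'\,\mathcal HU'-\frac43\int\psi_y'U^3,\qquad F(y):=4\eps\int|\psi_y|(U')^2 .
\end{equation}
By \eqref{l1}, the cubic term is $O(b^3|y|^{-1/2})$.

For the term containing $\mathcal H$, write $\psi=\psi_y$. The antisymmetry of $\mathcal H$ and two integrations by parts give
$$
\int\psi U'\,\mathcal HU'=\frac1{2\pi}\iint K(x,x')U(x)U(x')\,dx\,dx',\qquad
K=\partial_x\partial_{x'}\frac{\psi(x)-\psi(x')}{x-x'} ,
$$
first for $U\in C_c^\infty$ and then, by the bound below, for $U\in H^1$. We have
$$
K=\int_0^1s(1-s)\psi'''(sx+(1-s)x')\,ds=\frac{\psi'(x)+\psi'(x')}{(x-x')^2}-2\,\frac{\psi(x)-\psi(x')}{(x-x')^3}.
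$$
On the square $[l,l+1]\times[l',l'+1]$, we use the first expression if $|l-l'|\le1$ and the second one otherwise. This gives
$$
\sum_{l,l'\in\mathbb Z}\ \sup_{[l,l+1]\times[l',l'+1]}|K|\lesssim\|\psi_y'\|_{W^{3,1}}\lesssim|y|^{-1}.
$$
So the term containing $\mathcal H$ in \eqref{flux} is $O(b^2|y|^{-1})$.

Finally, let $F_0=F(-2)$. We have $0\le|\psi_{-2}|-|\psi_y|\le|x|^{-1}\one_{[y-1,-1]}$, so \eqref{l1} gives $0\le F_0-F(y)\lesssim\eps b^2y^2$. Altogether, for $y\le-2$,
\begin{equation}\label{tail}
F_0-Cb^2\bigl(|y|^{-1/2}+\eps y^2\bigr)\le e(y)\le F_0+Cb^2|y|^{-1/2}.
\end{equation}

\noindent
{\bf Step 3.} {\it An upper bound for the mass.}

\begin{proposition}\label{mass}
There are $b_0,\eps_0,c_0,C_0>0$ such that, if $\eps\le\eps_0$, every solution $U\in\Sigma$ of \eqref{P} with $b=b(U)\le b_0$ satisfies
$$
c_0b\le|U(0)|\le C_0b\qquad\text{and}\qquad\int_\R U\le C_0b-c_0b^2\log(1/\eps).
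$$
\end{proposition}
\begin{proof}
The upper bound on $|U(0)|$ is in \eqref{l1}. We first show that $|U(0)|\gtrsim b$ and $F_0\gtrsim b^2$ when $b$ and $\eps$ are small. If not, there are solutions $U_n$ with $\eps_n\to0$ and $0<b_n\to0$ for which either $U_n(0)/b_n\to0$ or $F_{0,n}/b_n^2\to0$. By \eqref{l1} and \eqref{tail}, we may assume that $W_n=U_n/b_n$ converges locally uniformly to a function $W$ with $b(W)\le1$, and that $F_{0,n}/b_n^2$ converges to a finite limit $F_\infty$.

If $\varphi$ is a Schwartz function, then $|D|\varphi=O((1+x^2)^{-1})$. So we can pass to the limit in \eqref{P}, and we get
$$
\int W\Bigl(|D|\varphi+\frac x2\varphi\Bigr)dx=0 .
$$
Since $\hat W\in H^{-1}$, this means that $(\hat W)'=2i|\xi|\hat W\in H^{-1}_{\rm loc}$. Hence $\hat W\in L^2_{\rm loc}$, and then $\hat W=\alpha e^{i\xi|\xi|}$ for some real $\alpha$. Thus $W$ is a multiple of the linear self-similar profile (compare \cite{GGM2}):
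$$
W(x)=\frac\alpha\pi\re\Bigl(e^{-ix^2/4}\int_{x/2}^\infty e^{is^2}ds\Bigr).
$$
In particular $W(0)=\alpha/\sqrt{8\pi}$, and $W(x)=\alpha\pi^{-1/2}\cos\bigl((x^2-\pi)/4\bigr)+o(1)$ as $x\to-\infty$. Dividing \eqref{tail} by $b_n^2$ and letting $n\to\infty$ and then $y\to-\infty$, we find $F_\infty=\alpha^2/2\pi$. Either assumption therefore forces $\alpha=0$, so that $W=0$ and $F_\infty=0$. But then \eqref{l2}, the upper bound in \eqref{tail} and the local uniform convergence show that $b(W_n)\to0$. This contradicts $b(W_n)=1$.

We now multiply \eqref{P} by $2\zeta$, where $\zeta(x)=x/(1+x^2)$. The functions $|D|\zeta=2x/(1+x^2)^2$, $\zeta'$ and $1-x\zeta$ are all $O((1+x^2)^{-1})$. Hence
$$
\int U=2\int\zeta U^2+O(b).
$$
By \eqref{l2}, $\int_0^\infty\zeta U^2\lesssim b^2$. By \eqref{tail},
$$
-\int_{-\infty}^0\zeta U^2\gtrsim\int_{-\eps^{-1/2}}^{-2}e(y)\,\frac{dy}{|y|}\ge F_0\log\frac1{2\sqrt\eps}-Cb^2 .
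$$
Since $F_0\gtrsim b^2$, the bound on the mass follows.
\end{proof}

\noindent
{\bf Step 4.} {\it A degree argument.}\\
Fix $\eps\le\eps_0$, and define $G\in\Sigma$ by $\hat G(\xi)=e^{i\xi|\xi|-\eps\xi^2}$. Then $\int G=1$ and $G(0)=\re\,(4\pi(\eps-i))^{-1/2}>0$. For real $f\in L^2$, the solutions of $(|D|+\eps\partial_x+x/2)U=f$ are given by
$$
\hat U(\xi)=M\hat G(\xi)-2i\int_0^\xi\frac{\hat G(\xi)}{\hat G(\xi')}\hat f(\xi')\,d\xi',\qquad M\in\R .
$$
By Schur's test, the kernel $\xi e^{-\eps(\xi^2-\xi'^2)}\one_{0<\xi'<\xi}$ defines a bounded operator on $L^2$. So $U\in H^1$, and $U\in\Sigma$ by the equation. It follows that
$$
U\longmapsto\bigl((|D|+\eps\partial_x+x/2)U,\ U(0)\bigr)
$$
is an isomorphism from $\Sigma$ onto $L^2(\R;\R)\times\R$. Let $\mathcal K(\sigma,U)$ be the preimage of $(U^2,\sigma)$. The map $\mathcal K:\R\times\Sigma\to\Sigma$ is continuous and compact, and
\begin{equation}\label{K}
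\|\mathcal K(\sigma,U)-\sigma G/G(0)\|_\Sigma\lesssim_\eps\|U\|_\Sigma^2 .
\end{equation}
The fixed points of $\mathcal K(\sigma,\cdot)$ are the solutions of \eqref{P} with $U(0)=\sigma$.

Let $\sigma_0=c_0b_0/2$, and consider the bounded open set
$$
\Omega=\{U\in\Sigma:\ b(U)<b_0,\ \|U\|_\Sigma<C_\eps b_0\},
$$
with $C_\eps$ as in \eqref{l3}. By Proposition \ref{mass} and \eqref{l3}, a fixed point in $\overline\Omega$ satisfies
\begin{equation}\label{fp}
|\sigma|/C_0\le b(U)\le|\sigma|/c_0,\qquad\|U\|_\Sigma\le C_\eps|\sigma|/c_0 .
\end{equation}
So there is no fixed point on $\partial\Omega$ when $|\sigma|\le\sigma_0$. For $\sigma=0$ the only fixed point in $\overline\Omega$ is $0$, and its index is $1$ by \eqref{K}. The degree of $I-\mathcal K(\sigma,\cdot)$ on $\Omega$ is therefore $1$ for all $|\sigma|\le\sigma_0$. By the continuation theorem of Leray and Schauder \cite{LS}, for each interval $[\sigma',\sigma'']\subset[-\sigma_0,\sigma_0]$ there is a connected set of fixed points $(\sigma,U)\in[\sigma',\sigma'']\times\Omega$ that meets both $\{\sigma=\sigma'\}$ and $\{\sigma=\sigma''\}$. The mass is continuous on $\Sigma$, so it takes all intermediate values on such a set.

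Since $\sigma_0$ does not depend on $\eps$, Proposition \ref{mass} and \eqref{fp} provide $\eps_*,c_*>0$ such that, for $\eps\le\eps_*$, every fixed point in $\Omega$ with $\sigma=\pm\sigma_0$ has mass less than $-c_*\log(1/\eps)$. The interval $[-\sigma_0,0]$ now gives $U^-$. Next, by \eqref{K} and \eqref{fp}, a fixed point in $\Omega$ has mass $\sigma/G(0)+O_\eps(\sigma^2)$. Hence, if $\sigma_1\in(0,\sigma_0)$ is small enough, all the fixed points in $\Omega$ with $\sigma=\sigma_1$ have positive mass. The interval $[\sigma_1,\sigma_0]$ then gives $U^+$, and Theorem \ref{self} is proved. \qed

\begin{thebibliography}{99}

\bibitem{ABS} C. J. Amick, J. L. Bona and M. E. Schonbek,
\emph{Decay of solutions of some nonlinear wave equations},
J. Differential Equations \textbf{81} (1989), 1--49.

\bibitem{BKV} R. Badreddine, R. Killip and M. Vi\c san,
\emph{Asymptotic stability of Benjamin--Ono multisolitons in $L^2(\R)$},
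arXiv:2606.12951.

\bibitem{Bo} J.-M. Bony,
\emph{Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace},
Journ\'ees \'Equations aux d\'eriv\'ees partielles, Saint-Jean-de-Monts, 1987.

\bibitem{CGH} M. Chen, B. Guo and L. Han,
\emph{Uniform local well-posedness and inviscid limit for the Benjamin-Ono-Burgers equation},
arXiv:1903.03291.

\bibitem{Di} D. B. Dix,
\emph{Temporal asymptotic behavior of solutions of the Benjamin-Ono-Burgers equation},
J. Differential Equations \textbf{90} (1991), 238--287.

\bibitem{ER} P. M. Edwin and B. Roberts,
\emph{The Benjamin-Ono-Burgers equation: an application in solar physics},
Wave Motion \textbf{8} (1986), 151--158.

\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller,
\emph{A proof of the soliton resolution conjecture for the Benjamin--Ono equation},
arXiv:2601.10488.

\bibitem{GGM2} L. Gassot, P. G\'erard and P. D. Miller,
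\emph{The Benjamin-Ono equation in the long-time limit: linearized self-similar universality},
arXiv:2606.02989.

\bibitem{Ge1} P. G\'erard,
\emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev},
ESAIM Control Optim. Calc. Var. \textbf{3} (1998), 213--233.

\bibitem{Ge2} P. G\'erard,
\emph{An explicit formula for the Benjamin--Ono equation},
Tunis. J. Math. \textbf{5} (2023), 593--603.

\bibitem{GSS} R. H. Grimshaw, N. F. Smyth and Y. A. Stepanyants,
\emph{Decay of Benjamin--Ono solitons under the influence of dissipation},
Wave Motion \textbf{78} (2018), 98--115.

\bibitem{GPWW} Z. Guo, L. Peng, B. Wang and Y. Wang,
\emph{Uniform well-posedness and inviscid limit for the Benjamin-Ono-Burgers equation},
Adv. Math. \textbf{228} (2011), 647--677.

\bibitem{HK} T. Hmidi and S. Keraani,
\emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited},
Int. Math. Res. Not. (2005), no. 46, 2815--2828.

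\bibitem{HZ} J. Holmer and K. Z. Zhang,
\emph{Benjamin-Ono soliton dynamics in a slowly varying potential revisited},
arXiv:2106.02971.

\bibitem{Ho} E. Hopf,
\emph{The partial differential equation $u_t+uu_x=\mu u_{xx}$},
Comm. Pure Appl. Math. \textbf{3} (1950), 201--230.

\bibitem{HuK} G. Huang and S. Kuksin,
\emph{The KdV equation under periodic boundary conditions and its perturbations},
Nonlinearity \textbf{27} (2014), R61--R88.

\bibitem{JS} H. Jia and V. \v Sver\'ak,
\emph{Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions},
Invent. Math. \textbf{196} (2014), 233--265.

\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c san,
\emph{Sharp well-posedness for the Benjamin--Ono equation},
Invent. Math. \textbf{236} (2024), 999--1054.

\bibitem{LS} J. Leray and J. Schauder,
\emph{Topologie et \'equations fonctionnelles},
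Ann. Sci. \'Ecole Norm. Sup. \textbf{51} (1934), 45--78.

\bibitem{Ma} Y. Matsuno,
\emph{Multisoliton perturbation theory for the Benjamin-Ono equation and its application to real physical systems},
Phys. Rev. E \textbf{51} (1995), 1471--1483.

\bibitem{Mo} L. Molinet,
\emph{A note on the inviscid limit of the Benjamin-Ono-Burgers equation in the energy space},
Proc. Amer. Math. Soc. \textbf{141} (2013), 2793--2798.

\bibitem{PT} H.-Y. Pan and S.-F. Tian,
\emph{Soliton resolution conjecture for the Benjamin-Ono equation in the sharp well-posedness space},
arXiv:2605.25327.

\bibitem{PV} F. Planchon and L. Vega,
\emph{Bilinear virial identities and applications},
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{Su} R. Sun,
\emph{Complete integrability of the Benjamin--Ono equation on the multi-soliton manifolds},
Comm. Math. Phys. \textbf{383} (2021), 1051--1092.

\bibitem{Ta} T. Tao,
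\emph{Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$},
J. Hyperbolic Differ. Equ. \textbf{1} (2004), 27--49.

\bibitem{Wu} Y. Wu,
\emph{Simplicity and finiteness of discrete spectrum of the Benjamin--Ono scattering operator},
SIAM J. Math. Anal. \textbf{48} (2016), 1348--1367.

\end{thebibliography}

\end{document}
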